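\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title{Normality of nilpotent varieties in $E_7$ and $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the nilpotent orbits with normal closure in $E_7$ and $E_8$. This proves a conjecture of Broer and finishes the classification for all complex simple Lie algebras. We also show, in every type, that normality of an orbit closure of codimension two in a normal one can be tested in codimension two.
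\end{abstract}
\maketitle

\section{Introduction}

Kostant proved that the nilpotent cone of a complex simple Lie algebra is normal \cite{Kos}. For the other nilpotent orbit closures, normality was decided in the classical types by Kraft--Procesi \cite{KP1,KP2} and Sommers \cite{S2}, in $G_2$ by Kraft \cite{Kr}, in $F_4$ by Broer \cite{B3}, and in $E_6$ by Sommers \cite{S1}. In $E_7$ and $E_8$, Broer gave a list of non-normal closures which was conjectured to be complete \cite[7.8]{B2} (see also \cite{AS,AM}). Normality was known there for some large orbits \cite{B1} and some small ones \cite{He,BGM}. Sommers reports in \cite{S1} that his techniques handle many more orbits but not all; those calculations are not included there. Fu--Juteau--Levy--Sommers determined the generic singularities of all the closures, in ten cases only up to normalization \cite{FJLS}.

Our main result is that Broer's list is complete.

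\begin{thm}\label{main}
In $E_7$, a nilpotent orbit has normal closure unless it is one of the $10$ orbits
\begin{gather*}
D_6(a_1),\ D_6(a_2),\ A_5'',\ A_4,\ A_3+A_2,\ D_4(a_1)+A_1,\\
A_3+2A_1,\ (A_3+A_1)',\ (A_3+A_1)'',\ A_3.
\end{gather*}
In $E_8$, a nilpotent orbit has normal closure unless it is one of the $31$ orbits
\begin{gather*}
E_7(a_1),\ E_7(a_2),\ D_7(a_1),\ E_7(a_3),\ E_6,\ D_6,\ E_6(a_1),\ E_7(a_4),\\
D_6(a_1),\ A_6,\ D_5+A_1,\ E_7(a_5),\ E_6(a_3)+A_1,\ D_6(a_2),\\
D_5(a_1)+A_2,\ A_5+A_1,\ D_5,\ E_6(a_3),\ D_4+A_2,\ D_5(a_1)+A_1,\\
A_5,\ D_5(a_1),\ D_4+A_1,\ A_4,\ A_3+A_2,\ A_3+2A_1,\\
D_4,\ D_4(a_1),\ A_3+A_1,\ 2A_2+A_1,\ A_3.
\end{gather*}
The listed orbits have non-normal closure.
\end{thm}

The last sentence is Broer's result. What we prove is the normality of the other $35$ closures in $E_7$ and $39$ closures in $E_8$. Many of them are covered by the following statement, which holds in every type. Its prototype is the Kraft--Procesi criterion for the classical groups \cite{KP2}.

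\begin{thm}\label{codim2}
Let $W\subset X$ be nilpotent orbit closures, with $X$ normal and $W$ of codimension two in $X$. If $W$ is normal along each orbit of codimension two in $W$, then $W$ is normal.
\end{thm}

The descent from large orbits to small ones, and the use of Koszul complexes and reflections of line bundles, come from \cite{B1,S1}. To these we add the minimal model program and the theory of log canonical centers of Kawamata, Ambro and Fujino \cite{Kaw,Am,Fuj}.

\section{Notation}

Let $G$ be simple with Lie algebra $\g$, and let $B$ be the Borel subgroup given by the positive roots. The simple roots $\al_i$ and fundamental weights $\om_i$ are numbered as in Bourbaki, and roots have square length $2$. We write $\lambda$ for the line bundle $G\times^B\C_{-\lambda}$ and its pullbacks; it is globally generated when $\lambda$ is dominant. Weights of polynomials are normalized so that the coordinate $x_\al$ on $\g_\al$ has weight $\al$. Thus a semi-invariant of weight $\lambda$ defines a divisor whose ideal sheaf is $\lambda$.

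For a set $J$ of simple roots, $P_J$ is the parabolic subgroup, $\n_J$ the nilradical of its Lie algebra, and $Y_J=G\times^{P_J}\n_J$. We put $H^i(J,\lambda)=H^i(Y_J,\lambda)$. These groups vanish for $i>0$ when $\lambda$ is a dominant character of $P_J$ \cite{B1}.

Let $M$ be a standard Levi subgroup containing the Levi factor of $P_J$, let $P_M$ be its parabolic subgroup, and let $Y_J^M$ be the analogue of $Y_J$ for $M$. An $M$-equivariant complex $F$ on $\m$ pulls back to $G\times^{P_M}\mathfrak p_M$, and we denote its cohomology complex by $\Ind F$. By flat base change,
\begin{equation}\label{ind}
R\Gamma(Y_J,\lambda)=\Ind R\Gamma(Y_J^M,\lambda).
\end{equation}

The weighted Dynkin diagram of an orbit gives an element $h$, a grading $\g=\bigoplus\g_i$, a parabolic subgroup $P$ with Levi factor $L$, and a resolution $G\times^P\g_{\ge2}$ of the closure. Diagrams, dimensions, component groups and the closure order are taken from \cite{Ca}, and induced orbits from \cite{dGE}. We call an orbit \emph{normal} if its closure is.

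\section{Method of Proof}

Let $X$ be a normal orbit closure and $\pi:Y\to X$ an equivariant resolution, so that $\C[Y]=\C[X]$. We produce smaller normal orbits in three ways.

First, let $Z\subset Y$ be a normal $G$-stable subvariety with $H^1(Y,I_Z)=0$. Then $\C[X]\to\C[Z]$ is onto, so $\pi(Z)$ has coordinate ring $\C[Z]$ and is normal. This is the method of \cite{B1,S1}.

Second, Theorem \ref{codim2} passes to orbits of codimension two.

Third, we exhibit an orbit closure as a log canonical (lc) center. Here Broer's list is useful in the opposite direction: a center known to be normal can often be identified from a bound on its dimension.

\section{Tools}

Orbit closures have symplectic normalizations, which are Gorenstein with canonical singularities \cite{Pa}. The first lemma bounds dimensions of centers.

\begin{lem}\label{disc}
Let $X$ be a normal orbit closure, and let $F$ be a prime divisor over $X$ whose center is an orbit closure of codimension $2k$. Then the log discrepancy of $F$ is at least $k$.
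\end{lem}

\begin{proof}
The symplectic form extends to a resolution containing $F$. Its restriction to $F$ is generically pulled back from the center \cite[Lemma 2.9]{Kal}. So along $F$ the form has rank at most $\dim X-2k+2$, and its top power vanishes to order at least $k-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{codim2}]
Take a $\mathbf Q$-factorial terminalization of $X$ \cite{BCHM}. Over the open orbit of $W$ it is transversally the minimal resolution of a Du Val singularity. Let $Z$ be the closure of the fundamental cycle. Since $X$ is affine, $-Z$ is $\mathbf Q$-linearly equivalent to an effective divisor, so by \cite{BCHM} we may run a minimal model program for $-Z$ over $X$. Nothing changes over the open orbit of $W$, where $-Z$ is already nef. We obtain a projective crepant morphism $\pi:Y\to X$ with $Y$ $\mathbf Q$-factorial and $-Z$ nef.

The sheaf $\cO_Y(-Z)$ is Cohen--Macaulay \cite[5.25]{KM}, and it has no higher direct images by Kawamata--Viehweg vanishing. Its direct image is the ideal $I$ of $W$, because it is defined by valuations centered on $W$ and equals $I$ at the generic point of $W$.

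Let $x$ be the generic point of an orbit of codimension $n\ge6$ in $X$. Every subvariety of codimension at most two in $Y$ is the center of a divisor of log discrepancy at most two. By Lemma \ref{disc} such a subvariety cannot lie over $x$, so the fiber over $x$ has dimension at most $n-3$. By duality, $H^2_x(I)$ is dual to the stalk of $R^{n-2}\pi_*\cO_Y(Z)$ at $x$, and hence is zero. As $X$ is normal, $H^1_x(\cO_W)=0$.

Let $W^\nu$ be the normalization of $W$. The associated points of $\cO_{W^\nu}/\cO_W$ are generic points $x$ of boundary orbits with $H^1_x(\cO_W)\neq0$. We have excluded those of codimension at least four in $W$, and the hypothesis excludes the rest.
\end{proof}

For our second tool, let $Y=G\times^PV$ be birational onto a normal orbit closure $X$. Here either $V=\g_{\ge2}$ and $V_0=\g_2$, or $V=\n_J$ and $V_0=\n_J/[\n_J,\n_J]$. The canonical bundle of $Y$ is $-\delta$, where $\delta$ is the sum of the roots of $\g_1$ in the first case and $\delta=0$ in the second. In the first case the relative canonical divisor is defined by a relative invariant $\Pf$ on $\g_2$ of weight $\delta$.

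Let $\fa=\prod\fa_j^{t_j}$, where $\fa_j$ is generated by an irreducible $L$-submodule $U_j\subset\C[V_0]$ of highest weight $\lambda_j$. The $t_j$ are rational, and nonnegative unless $\dim U_j=1$. An lc center of $(V_0,\fa)$ determines a subvariety of $Y$. We call its image in $X$ a \emph{center}.

\begin{prop}\label{lc}
Suppose that $(V_0,\fa)$ is lc and that $\delta+\sum t_j\lambda_j$ is dominant.
\begin{enumerate}
\item A center $W$ is normal if it is normal at the generic point of every center properly contained in it. In particular, minimal centers are normal.
\item If a log resolution has exactly two lc places $F,F'$ and $F\cap F'$ is irreducible, then the image of $F\cap F'$ in $X$ is the intersection of the images of $F$ and $F'$.
\end{enumerate}
\end{prop}

\begin{proof}
Take an equivariant log resolution $Y'\to Y$ on which $\fa_j$ becomes $\cO(-F_j)$. Let $f:Y'\to X$ be the composite and put $D=\sum t_jF_j-K_{Y'/Y}$. This divisor is $G$-stable, hence $f$-exceptional.

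For $N$ sufficiently divisible, the Cartan product of the $U_j^{Nt_j}$ generates $\cO(-N\sum t_jF_j)$. After twisting by $N\delta$ it has dominant highest weight, so it defines a globally generated bundle on $G/P$. Hence $-(K_{Y'}+D)$ is semiample. Part (2) now follows from the Koll\'ar--Shokurov connectedness theorem \cite[5.48]{KM}.

Write $D=T+\{D\}-A$, where $T$ is the sum of the lc places and $A\ge0$ is integral. After a blowup, $W=f(F)$ for a component $F$ of $T$. Consider
$$\cO_X=f_*\cO(A)\to f_*\cO_F(A)\to R^1f_*\cO(A-F).$$
The middle term contains $\cO_{W^\nu}$, and the first map has image $\cO_W$. So $\cO_{W^\nu}/\cO_W$ embeds in the last term. The divisor $A-F-(K_{Y'}+T-F+\{D\})$ is semiample. By the Ambro--Fujino torsion-freeness theorem \cite[3.16.3]{Fuj}, every associated point of the last term is therefore the generic point of $X$ or of the image of a stratum of $T-F$. This proves (1).
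\end{proof}

Let $q$ be the basic invariant of an irreducible regular prehomogeneous space, with $b$-function $\prod(s+a_i)$. Put $c=\min a_i$, and let $\kappa$ be its multiplicity. The integral $\int|q|^{2s}e^{-|x|^2}$ equals $\prod\Gamma(s+a_i)$ up to an exponential factor \cite[Ch.~6]{Ig}. So $c$ is the lc threshold of $q$, and at most $\kappa$ lc places of $q^c$ meet on a log resolution. It follows that a chain of lc centers has at most $\kappa$ members \cite[4.42]{Kol}. All centers are cones and their intersections are unions of centers, so there is a unique minimal one. We need the following values from \cite{Ki}; for $\C^k\otimes\C^n$ the space $\C^n$ is orthogonal and $q$ is the Gram determinant.
\begin{equation}\label{bf}
\begin{array}{l|c|c}
\text{space}&c&\kappa\\\hline
\text{square matrices},\ \wedge^2\C^6,\ \wedge^3\C^7,\ \text{half-spin }\C^{32}&1&1\\
\C^k\otimes\C^n,\ n\ge k+2&1&1\\
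\C^k\otimes\C^{k+1}&1&2\\
\wedge^2\C^5\otimes\C^3&1&3\\
\wedge^2\C^6\otimes\C^2&5/6&1
\end{array}
\end{equation}
When $c=\kappa=1$, the hypersurface $q=0$ is the only lc center, and it is normal.

\medskip
Our third tool extends the type $A$ reflection of \cite[\S4]{S1}. A \emph{wall} of $J$ is a Levi subsystem of rank $|J|+1$ containing $J$. It has a base $J\cup\{\gamma\}$ with $\gamma$ positive, and we call it \emph{simple} if $\gamma$ is simple. Let $K$ be its component containing $\gamma$, and let $\varpi$ be the fundamental weight of $K$ at $\gamma$. For a character $\lambda$ of $P_J$ put $r=-(\lambda,\gamma)$.

The wall is \emph{admissible} for $\lambda$ if $-r\varpi$ has no higher cohomology on the cotangent bundle of the corresponding flag variety of $K$. This holds in the following cases.
\begin{itemize}
\item $r\le0$.
\item $K=A_l$, $\gamma$ is the $m$-th node, and $r\le l+2-2\min(m,l+1-m)$. This is \cite[\S4]{S1}.
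\item $r=1$, $K$ has type $D$, and the parabolic has as relative invariant a Gram determinant with $n>k$ or the Pfaffian on $\wedge^2\C^6$. This invariant has weight $2\varpi$ and threshold $1$, so Kawamata--Viehweg vanishing applies with half its divisor as boundary.
\end{itemize}

\begin{lem}\label{walls}
Suppose that a simple wall, with Levi subgroup $M$, is admissible for $\lambda$ and has $r>0$. Let $w=w_Mw_J$ be the product of longest elements. Then $H^*(J,\lambda)\cong H^*(wJ,w\lambda)$. If all walls are admissible for $\lambda$, then $H^i(J,\lambda)=0$ for $i>0$.
\end{lem}

\begin{proof}
Deform $Y_J^M$ over a line with coordinate $t$ by adding $\C\varpi$ to the nilradical, and do the same for $Y^M_{wJ}$. Over $t\ne0$ both deformations are the family of orbits $M\cdot t\varpi$, and $\lambda$ corresponds to $w\lambda$. The central fibers are irreducible and generically finite over $\m$. So both total spaces are small resolutions of the same normal variety, finite over $\m\times\C$.

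As $t=0$ is a principal divisor, $\lambda$ and $w\lambda$ have isomorphic modules of sections. Neither has higher cohomology on the central fiber, hence none on the total space by the graded Nakayama lemma. Reducing modulo $t$ gives $R\Gamma(Y_J^M,\lambda)\cong R\Gamma(Y_{wJ}^M,w\lambda)$. Now apply \eqref{ind}.

The element $w$ changes the sign of $r$ for the given wall and preserves it for all others. So if all walls are admissible, repeated reflection leads to a dominant weight.
\end{proof}

Vector bundles are reduced to line bundles as follows. Let $J=J_0\sqcup J_1$ with $J_0\perp J_1$. For $\lambda$ orthogonal to $J_0$ and dominant for $J_1$, let $F_\lambda$ be the irreducible bundle on $Y_J$ of highest weight $\lambda$. It is the direct image of $\lambda$ from $G\times^{P_{J_0}}\n_J\subset Y_{J_0}$. The Koszul complex of this inclusion gives:

\begin{lem}\label{drop}
Suppose that for every sum $\sigma$ of $d\ge0$ distinct positive roots of $J_1$ we have $H^i(J_0,\lambda+\sigma)=0$ for $i>d$. Then $H^i(Y_J,F_\lambda)=0$ for $i>0$.
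\end{lem}

Finally, we quote the following from the main theorem and graphs of \cite{FJLS}. A pair $(\cO,\cO')$ stands for the Slodowy slice of $\overline\cO$ at $\cO'$.
\begin{enumerate}
\item[(F1)] In $E_7$, the closure of an orbit not listed in Theorem \ref{main} is normal at each of its minimal degenerations.
\item[(F2)] In $E_8$, the following slices are normal:
\begin{itemize}
\item $(E_8(b_6),A_7)$, $(D_5+A_2,A_6+A_1)$, $(D_5+A_2,E_7(a_4))$, $(A_6+A_1,A_6)$ and $(A_4+A_2,A_4+2A_1)$, of type $A_1$;
\item $(2A_3,D_4(a_1)+A_2)$ and $(A_4+A_1,D_4(a_1)+A_2)$, of type $a_2$;
\item $(A_4+A_3,A_4+A_2+A_1)$, the singularity $\chi$.
\end{itemize}
\item[(F3)] In $E_8$, the surfaces $(E_8(b_6),E_6(a_1)+A_1)$, $(D_7(a_2),D_5+A_2)$, $(A_7,D_7(a_2))$ and $(E_6(a_1)+A_1,D_7(a_2))$ are irreducible.
\end{enumerate}

We now go through the orbits. An arrow $\cO\to\cO'$ means that $\cO'$ has codimension two in $\overline\cO$ and that Theorem \ref{codim2} is applied.

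\section{The large orbits in $E_7$}

Starting from the nilpotent cone and using (F1), we obtain normality along the chains
\begin{gather*}
E_7\to E_7(a_1)\to E_7(a_2)\to E_7(a_3)\to E_6(a_1)\to E_7(a_4)\to A_6,\\
A_6\to E_7(a_5)\to E_6(a_3)\to D_5(a_1)+A_1\to A_4+A_2\to A_4+A_1,\\
E_7(a_2)\to E_6,\qquad E_7(a_3)\to D_6,\qquad E_7(a_4)\to D_5+A_1\to D_5,\\
E_6(a_3)\to A_5',\qquad D_5(a_1)+A_1\to D_5(a_1).
\end{gather*}

\section{The large orbits in $E_8$}

The orbits $E_8$ and $E_8(a_1),\dots,E_8(a_4)$ are normal by \cite{Kos,B1}. Each parent in the following table is even with Levi type $J$. We choose $J$ of that type so that it has a simple wall with the indicated $K$.
$$\begin{array}{l|l|l|l}
\text{parent}&J&K\supset K\cap J&\text{new orbit}\\\hline
E_8(a_3)&3A_1&D_4\supset3A_1&E_7\\
E_8(a_4)&4A_1&A_3\supset2A_1&E_8(b_4)\\
E_8(b_4)&A_2+2A_1&A_1\supset\emptyset&E_8(a_5)\\
E_8(a_5)&A_2+3A_1&D_4\supset3A_1&D_7\\
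E_8(a_5)&A_2+3A_1&A_3\supset2A_1&E_8(b_5)\\
E_8(b_5)&2A_2+A_1&A_1\supset\emptyset&E_8(a_6)
\end{array}$$
For $K=A_1,A_3,D_4$, let $Z\subset Y_J$ be defined respectively by $x_\gamma$, the $2\times2$ determinant, or the Gram determinant on $\C^2\otimes\C^4$. It is a normal divisor of weight $\mu=2\varpi$. Its image is the closure of the orbit induced from the orbit $0$, $(2,1,1)$ or $(3,2,2,1)$ of $K$, which is the new orbit. So it suffices to show that all walls are admissible for $\mu$.

The possible walls, with the value $r_0$ up to which $r$ is known to be admissible, are
$$\begin{array}{c|ccccccccc}
K&A_1&A_2&A_3&A_3&A_4&A_5&D_4&D_5&E_6\\
K\cap J&\emptyset&A_1&A_2&2A_1&A_2{+}A_1&2A_2&3A_1&A_2{+}2A_1&2A_2{+}A_1\\
|\varpi|^2&\frac12&\frac23&\frac34&1&\frac65&\frac32&2&3&6\\
r_0&1&2&3&1&2&1&1&1&0
\end{array}$$
Since $\mu$ is a sum of positive roots, it is not a negative multiple of any $\varpi$. Hence $r>0$ implies $r^2|\varpi|^2<|\mu|^2$. This settles the rows with $K=A_1$, where $|\mu|^2=2$. It also settles the rows with $K=A_3$: there $|\mu|^2=4$, and there are no $A_1$ walls because $5A_1$ and $A_2+4A_1$ are not Levi types.

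In the $D_4$ rows $\mu=2\beta$, where $\beta$ is the highest root of $D_4$, so $r\le2$ for every wall. For a wall with $r_0\le1$, the element $w_Mw_J$ preserves $J$ and acts on $J^\perp$ as the reflection in $\varpi$. Up to sign, $\beta$ is the only root orthogonal to $J$ whose sum with the three isolated roots of $J$ lies in twice the root lattice. So the reflection sends $\beta$ to $\pm\beta$, and therefore $r\le0$.

\section{$A_5+A_1$ in $E_7$ and $E_6+A_1$ in $E_8$}

Take $J=\{1,2,3,5,6\}$. Then $Y_J$ resolves the normal closure of $E_7(a_5)$ or $E_8(b_5)$. The summand of $\n_J/[\n_J,\n_J]$ at $\al_4$ is the space of pencils of $3\times3$ matrices. Let $Z\subset Y_J$ be the scheme where the determinant of the pencil, a binary cubic, has zero Hessian.

\step1 Pencils with zero determinant have codimension four, by Kronecker's classification. Away from them, $Z$ is locally a product of a smooth variety and the nilpotent cone of $\mathfrak{gl}_3$. So $Z$ has codimension two, and the Hilbert--Burch resolution of the twisted cubic pulls back to
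$$0\to F_{3\theta-\al_2}\to F_{2\theta}\to I_Z\to0,$$
where $\theta$ is the highest root of $E_6$. Thus $Z$ is Cohen--Macaulay and regular in codimension one, hence normal.

\step2 Apply Lemma \ref{drop} with $J_0=\{1,3,5,6\}$. Write $\al_2=\ep_1-\ep_2$ and $\theta=\ep_1-\ep_3$ in the system $\Psi$ of type $A_2$ that they span. The weights to consider are
$$(2,0,-2),\quad(3,-1,-2),\quad(2,1,-3),\quad(3,0,-3).$$
The projection of any root to the span of $\Psi$ is $0$, a root of $\Psi$, or some $\pm\ep_i$. The walls of $J_0$ have type $A_1$, $A_3$ or $A_5$.

For type $A_1$, $\gamma$ lies in $\Psi$ or is orthogonal to it, so $r\le0$. For type $A_3$, we have $r\le3$. For type $A_5$, the projection of $\gamma$ to the span of $J_0$ has square length $4/3$. So either $\gamma\perp\Psi$, or $\gamma$ lies in $E_6$ and projects to $\ep_1$, $\ep_2$ or $-\ep_3$. Thus $r\le1$. All walls are admissible, so $H^1(I_Z)=0$ and the image of $Z$ is normal.

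\step3 The same argument applies in $E_6$. There the image has codimension at most four in the closure of $D_4(a_1)$, by Lemma \ref{disc} for the blowup of $Z$. Since $A_3+A_1$ is not normal \cite{S1}, the image is the closure of $2A_2+A_1$. This orbit induces to $A_5+A_1$ in $E_7$ and to $E_6+A_1$ in $E_8$.

\section{From $E_8(b_6)$ to $A_6+A_1$ in $E_8$}

We use the chains
\begin{gather*}
E_6+A_1\to E_8(b_6)\to A_7\to D_7(a_2)\to D_5+A_2\to A_6+A_1,\\
E_8(b_6)\to E_6(a_1)+A_1.
\end{gather*}
In view of (F2), we only need the normality of the four irreducible surfaces in (F3).

The first contains the slice from $E_6(a_1)+A_2$ to $E_6(a_1)+A_1$ in the subalgebra $E_6+A_2$. The second contains the slice from $(9,5,1,1)$ to $(9,3,3,1)$ in $\mathfrak{so}_{16}$. These smaller slices are Du Val surfaces \cite{KP2}, so in both cases equality holds.

Let $S$ be one of the other two surfaces. The central torus of the Levi subgroup $D_7$ acts on $S$, and its weights on $\g$ are $0,\pm1,\pm2$. The action on $S$ is nontrivial, since neither $A_7$ nor $E_6(a_1)+A_1$ meets this Levi subalgebra. So the normalization of $S$ is a Du Val singularity with a Hamiltonian torus action commuting with the contracting action. It therefore has the form $uv=z^n$, where $z$ is the moment map and $u,v$ have opposite nonzero weights.

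The ring $\C[S]$ is generated by bihomogeneous linear functions on the slice. These restrict to multiples of monomials, and $z$ is among them. Since $\C[S]$ has finite codimension in its normalization, it contains an odd power of $u$. This power is a product of generators $u^j$, and the bound on the weights gives $j\le2$. Hence $u\in\C[S]$, and likewise $v\in\C[S]$.

\section{$E_8(a_7)$}

Let $J$ omit only $\al_4$. Then $Y_J$ resolves the closure of $A_6+A_1$, and $V_0$ is the space of maps $\C^5\to\C^2\otimes\C^3$. The maximal minors of $x\in V_0$ form a $2\times3$ matrix $v(x)$. Let $\fa$ be generated by the $2\times2$ minors of $v(x)$. They span an irreducible module of degree $10$ and highest weight $\om_1$, which is dominant.

Resolve $V_0$ by blowing up the rank strata in turn. The divisor $F_j$ over corank $j$ has log discrepancy $j(j+1)$, and $v$ vanishes on it to order $j$. The induced map to $\PP^5$ is $GL_6$-equivariant, hence a fiber bundle compatible with the $F_j$. The ideal $\fa$ becomes $\cO(-\sum2jF_j)$ times the pullback of the ideal of $\PP^1\times\PP^2\subset\PP^5$, a smooth subvariety of codimension two. So the pair is lc, and $F_1$ is its only lc place.

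By Proposition \ref{lc} its center is normal, and by Lemma \ref{disc} it has dimension $208$ or $210$. The only orbit of these dimensions outside Broer's list is $E_8(a_7)$.

\section{$A_4+A_3$, $A_4+A_2+A_1$, $A_4+A_2$, $A_4+2A_1$ in $E_8$}

For $E_8(a_7)$ we have $h=2\om_5$ and $\g_2=\wedge^2\C^5\otimes\C^4$. Write the roots of $\g_2$ as $(ij;k)=\ep_i+\ep_j+\eta_k$, with $(12;1)$ highest. The inner product of $(ij;k)$ and $(i'j';k')$ is $|\{i,j\}\cap\{i',j'\}|+\delta_{kk'}-1$. Let $q(x)=\det(\operatorname{ad}x:\mathfrak l\to\g_2)$. Its weight $\psi$ is the sum of the roots of $\g_2$, which is dominant. We take $\fa=q^{2/3}$.

\step1 Complete $x\in\g_2$ to an $\mathfrak{sl}_2$-triple $(x,h',f')$ with $h'\in\mathfrak l$ and $f'\in\g_{-2}$, and put $\xi=h-h'$. After conjugation, $\xi$ is dominant for $L$. The map $\operatorname{ad}x:\mathfrak l\to\g_2$ is injective in positive $\xi$-degrees and surjective in the others. Hence $\overline{Lx}$ is the closure of $L\cdot\g_2^{\xi\le0}$. Moreover $\xi$ contracts the transverse slice $x+\g_2^{f'}$, with positive weights whose sum is
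$$A(\xi)=\sum_{\al\text{ in }\g_2}\max(\al(\xi),0)-2\rho_L(\xi).$$
On this slice $q$ is homogeneous of degree $\psi(\xi)$.

There are finitely many $L$-orbits. By descending induction on them, using the weighted blowup of each slice, the pair is lc if $\frac23\psi(\xi)\le A(\xi)$ for all $x$. In that case $\overline{Lx}$ is an lc center exactly when equality holds.

\step2 Define $c_\al$ for $\al=(ij;k)$ by the table, with $c_\al=0$ for the pairs not shown.
$$\begin{array}{c|l|c}
k&c_\al=1&c_\al=\frac23\\\hline
1&12,13,14,15,23,24,25,34,35&45\\
2&12,13,14,15,23,24,25&34\\
3&12,13,14,15,23&24\\
4&12,13,23&14
\end{array}$$
In $\sum c_\al\al$, the coefficients of the $\ep_i$ are $\frac13(44,38,32,26,20)$ and those of the $\eta_k$ are $\frac13(29,23,17,11)$. Thus $\sum c_\al\al=\frac23\psi+2\rho_L$. As $0\le c_\al\le1$, the inequality of Step 1 holds. Equality forces $\al(\xi)\le0$ whenever $c_\al<1$. So every lc center contains the span $V'$ of the root spaces with $c_\al<1$. (Zonotope conditions of this kind appear, for another purpose, in \cite{SV}.)

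\step3 Write $\xi=(a;b)$ if $\xi$ takes the value $a_i+a_j+b_k$ on $(ij;k)$. Let $x_1$ and $x_2$ be sums of root vectors for the simple systems
\begin{align*}
A_4+2A_1&:\ (45;2),(13;3),(24;4),(35;1),(15;4),(25;3),\\
3A_2+A_1&:\ (14;2),(25;3),(24;4),(35;2),(34;3),(15;4),(45;1).
\end{align*}
The corresponding elements $\xi$ are $3\xi_1$ and $3\xi_2$, where
$$\xi_1=(1,1,0,0,0;0,0,-1,-1),\qquad\xi_2=(1,1,1,0,0;0,-1,-1,-1).$$
We find $A(\xi_1)=8$, $\psi(\xi_1)=12$, $A(\xi_2)=12$ and $\psi(\xi_2)=18$. So both $\overline{Lx_i}$ are lc centers.

The space $\g_2^{\xi_i\le0}+\g_{\ge4}$ is the sum of the eigenspaces of $h-\xi_i$ with eigenvalue at least $2$. The elements $h-\xi_1$ and $h-\xi_2$ are $L$-conjugate to $\om_4+\om_7$ and $\om_3+\om_6$. These are the diagrams of $A_4+A_3$ and $A_4+A_2+A_1$, so the closures of these two orbits are centers.

\step4 The space $\g_2^{\xi_2=0}$ is the sum of the root space $(45;1)$ and the space of $3\times3$ pencils spanned by $(i4;k)$ and $(i5;k)$ for $i\le3$, $k\ge2$. A general pencil is equivalent to one supported on $i+k=5$, and these roots and $(45;1)$ all occur in $V'$. So every lc center contains $x_2$.

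By Proposition \ref{lc}, $A_4+A_2+A_1$ is normal. No orbit lies strictly between it and $A_4+A_3$, so $A_4+A_3$ is normal by (F2). Using (F2) again,
$$A_4+A_2+A_1\to A_4+A_2\to A_4+2A_1.$$

\section{$2A_3$, $A_4+A_1$, $D_4(a_1)+A_2$ in $E_8$}

For $A_4+2A_1$ we have $h=\om_4+\om_8$ and $\delta=\om_4-\om_8$. The space $\g_2$ consists of pairs of maps $y:\C^2\to\C^3$ and $x:\C^3\to\C^6$, with $\C^6$ orthogonal. The basic invariants are the Gram determinants $q_1$ of $x$ and $q_2$ of $xy$. Their weights are $\om_4-3\om_8$ and $2\om_8$, so $\Pf=q_1q_2$. The divisors $q_i=0$ map onto the two components of the boundary, which are the closures of $2A_3$ and $A_4+A_1$.

Let $\mathfrak b$ be the ideal of $2\times2$ minors of $y$. Its generators have highest weight $\om_3-\om_4+2\om_8$. We use $\fa=q_1\mathfrak b^2$ and $\fa=q_2$. The weights to check are $2\om_3$ and $\om_4+\om_8$, and both are dominant.

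Blow up the rank strata of $y$. The pair $\mathfrak b^2$ is lc, and its only lc place is the divisor $F$ over rank one. On the blowup, $q_2$ is $\mathfrak b^2$ times the pullback, under a smooth map, of the Gram determinant on $\C^2\otimes\C^6$. By \eqref{bf}, each of our two pairs is lc with exactly two lc places, $F$ and the strict transform of $q_i=0$. Their intersection is irreducible.

The log discrepancy of $F$ over $X$ is $2+\operatorname{ord}_F\Pf=4$. So its center has dimension at least $192-8=184$. If $y$ has rank one, it can be conjugated into the root spaces involving $\al_2$, and all other roots of $\g_{\ge2}$ involve $\al_2$. So the center lies in the closure of the Richardson orbit of the maximal parabolic at $\al_2$. That orbit is $D_4(a_1)+A_2$, of dimension $184$, and so equality holds.

Both boundary components contain this orbit. By Proposition \ref{lc}(2) there are no further centers. Proposition \ref{lc}(1) and (F2) show that all three orbits are normal. Then $D_4(a_1)+A_2\to A_3+A_2+A_1$.

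\section{$D_4+A_1$ in $E_7$}\label{d4a1}

Let $M$ have type $D_6$, and let $\theta=\om_1$ be the highest root of $E_7$. We use coordinates in which $\al_7,\al_6,\al_5,\al_4,\al_2$ are $\ep_1-\ep_2,\dots,\ep_5-\ep_6$, while $\al_3=\ep_5+\ep_6$ and $\al_1=\frac12(\theta-\sum\ep_i)$.

For $J=\{2,3,4,6,7\}$, the variety $Y_J$ resolves the closure of $D_5(a_1)+A_1$. The summand at $\al_5$ is $\C^3\otimes\C^6$. Let $Z_1$ and $Z_0$ be the subschemes of $Y_J$ where the Gram matrix has rank at most $1$ and $0$ respectively.

The Gram map is smooth on matrices of rank three. Counting isotropic subspaces shows that $Z_0$ has codimension six, so the map is flat. The matrices of rank less than three have codimension one in $Z_0$ and two in $Z_1$. Hence $Z_0$ is a reduced complete intersection and $Z_1$ is normal. Writing $(a,b,c)$ for $a\ep_1+b\ep_2+c\ep_3$, the resolution of \cite{Jo} gives
$$0\to F_{(3,3,2)}\to F_{(3,2,1)}\to F_{(2,2,0)}\to I_{Z_1}\to0.$$
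The Gram matrix is the square of the element of $\mathfrak{so}_{12}$. So $Z_1$ maps onto the closure of the orbit induced from $(3,2^4,1)$, which is $D_4+A_1$. Its normality therefore follows from the case $c=0$ of the next lemma. The case $c=1$ is for Section \ref{d4}.

\begin{lem}\label{gram}
The bundle $F_{\lambda+c\theta}$ has no higher cohomology in these cases:
\begin{itemize}
\item $c=0$ and $\lambda=(2,2,0)$, $(3,2,1)$, $(3,3,2)$;
\item $c=1$ and $\lambda=(2,0,0)$, $(3,1,0)$, $(4,1,1)$, $(3,3,0)$, $(4,3,1)$, $(4,4,2)$.
\end{itemize}
\end{lem}

\begin{proof}
Apply Lemma \ref{drop} with $J_0=\{2,3,4\}$. The nonzero sums $\sigma$ are $(1,-1,0)$, $(0,1,-1)$, $(1,0,-1)$ for $d=1$; then $(1,0,-1)$, $(2,-1,-1)$, $(1,1,-2)$ for $d=2$; and $(2,0,-2)$ for $d=3$. Put $\mu=\lambda+\sigma$, and let $e(\mu)\ge0$ be the least integer above which $H^*(J_0,\mu+c\theta)$ vanishes. We need $e(\mu)\le d$.

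The walls of $J_0$ correspond to the following restricted roots, with $i,j\le3$:
\begin{itemize}
\item $\theta$ and $\ep_i\pm\ep_j$, of type $A_1$, admissible for $r\le1$;
\item $\ep_i$, of type $D_4$, admissible for $r\le1$;
\item $\frac12(\theta\pm\ep_1\pm\ep_2\pm\ep_3)$, of type $A_4$, admissible for $r\le4$.
\end{itemize}
In every case $\sum|\mu_i|\le8+2c$, so the $A_4$ walls are admissible. The other walls are admissible too, unless $\mu_3=-2$ or $\mu=(4,-1,-1)$. In these exceptional cases $d\ge2$, so it is enough to show $e(\mu)\le2$.

Consider a simple wall of type $A_1$ or $D_4$ with $r=2$, and let $E$ be its divisor, of weight $\beta=2\varpi$. In the Levi subgroup of the wall, $R\Gamma(\cO_E)$ is the coordinate ring of the image of $E$, which is a point or the minimal orbit closure of $D_4$. This image has trivial dualizing sheaf and dimension $\dim E-1$, so duality gives $R\Gamma(\om_E)\cong R\Gamma(\cO_E)[-1]$. Since $\om_E=\cO_E(-\beta)$, we obtain from \eqref{ind} that $R\Gamma(E,\mu+c\theta)\cong R\Gamma(E,\mu+\beta+c\theta)[-1]$. The ideal sequence of $E$ then gives
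$$e(\mu)\le1+\max\bigl(e(\mu+\beta),e(\mu+2\beta)\bigr).$$

If $\mu_3=-2$ and $\mu_2\ge1$, take $\beta=2\ep_3$. All walls are admissible for $\mu+\beta$ and $\mu+2\beta$, so $e(\mu)\le1$. Taking $\beta=\ep_2-\ep_3$ gives in the same way $e(4,0,2)\le1$ and $e(4,-1,1)\le1$. Hence $e(4,0,-2)\le2$, and $e(4,-1,-1)=e(4,-1,1)\le1$ by Lemma \ref{walls}.
\end{proof}

By (F1), we also get $D_4+A_1\to A_3+A_2+A_1$.

\section{The small orbits}

We apply Proposition \ref{lc} to the Dynkin resolutions below. In each row $q$ is the invariant of the large summand of $\g_2$, and $x$ is the coordinate on the summand $\C$. Rows 1--6 are in $E_8$ and rows 7--11 in $E_7$.
{\small
$$\begin{array}{r|l|l|l|l|l}
&\text{parent}&\g_2&\Pf&\fa&\text{new orbits}\\\hline
1&A_3{+}A_2{+}A_1&\wedge^2\C^5\otimes\C^3&q&q&D_4(a_1){+}A_1\\
2&D_4(a_1){+}A_1&\C\oplus\wedge^2\C^6\otimes\C^2&x^4q&x^{-1}q^{5/6}&2A_2{+}2A_1\\
3&2A_2{+}2A_1&\C^5\otimes\C^6&q^2&q&2A_2\\
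4&A_2{+}3A_1&\wedge^3\C^7&q^3&q&A_2{+}2A_1\\
5&A_2{+}2A_1&\C^3\otimes\C^{10}&q^4&q&A_2{+}A_1\\
6&A_2{+}A_1&\C\oplus\C^{32}&x^{10}q^3&x^{-2}q,\ x\,\mathfrak j^5&4A_1,\ A_2\\\hline
7&A_3{+}A_2{+}A_1&\wedge^2\C^5\otimes\C^3&1&q&D_4(a_1)\\
8&D_4(a_1)&\wedge^2\C^6\otimes\C^2&1&q^{5/6}&2A_2{+}A_1\\
9&2A_2{+}A_1&\C\oplus\mathrm{Mat}_4&x^2q^2&xq&2A_2,\ A_2{+}3A_1,\\
&&&&&A_2{+}2A_1\\
10&A_2{+}2A_1&\C^3\otimes\C^6&q^2&q&A_2{+}A_1\\
11&A_2{+}A_1&\C\oplus\C^2\otimes\C^8&x^4q^2&q,\ xq^{1/2}&4A_1,\ A_2
\end{array}$$}%
The parent of row 4 comes from $2A_2\to A_2+3A_1$.

When $\g_2$ is irreducible, dominance is automatic. In rows 2, 6, 9, 11 the weights of $(x,q)$ are respectively
$$(\om_2-\om_7,2\om_7),\quad(\om_1-\om_8,2\om_8),\quad(\om_3-\om_6,\om_6),\quad(\om_6-\om_1,2\om_1).$$
In row 6, $\mathfrak j$ is the ideal of partial derivatives of $q$, with highest weight $\om_2-\om_1+\om_8$. Dominance follows in each case.

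\emph{Rows 1 and 7.} Here $q$ is the Chow form of $\mathrm{Gr}(2,5)\subset\PP^9$. The plane spanned by $f_1\wedge f_2$, $f_3\wedge f_4$ and $f_5\wedge(f_1+f_3)$ meets the Grassmannian in exactly these three reduced, linearly independent points. So $q=0$ has three branches crossing normally there. By \eqref{bf}, the triple locus through this point is the minimal lc center. Its blowup has log discrepancy $6$ over $X$ in row 1, and $3$ in row 7.

\emph{Rows 2 and 8.} Here $q$ is the discriminant of the Pfaffian cubic of the pencil. The map to binary cubics is smooth at a pencil with a single Jordan block. So near that pencil $q=0$ is transversally a cusp, and the cuspidal locus is the unique lc center. Its blowup has log discrepancy $4$ over $X$ in row 2, and $2$ in row 8.

\emph{Row 3.} The locus of matrices of rank at most four has codimension two, and $q$ has multiplicity two along it. By \eqref{bf} it is the minimal lc center. Its blowup has log discrepancy $6$ over $X$.

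In rows 1, 2, 3, 7, 8, Lemma \ref{disc} shows that the minimal center has dimension at least $170$, $168$, $156$, $94$, $90$ respectively. It is normal, and the new orbit is the only orbit in the boundary of the parent that satisfies this bound and is outside Broer's list.

\emph{Rows 4, 5, 6, 10, 11.} Each $\fa$ has a single lc center, $q=0$ or $x=0$. These divisors map onto the components of the boundary, which are the closures of the new orbits.

For $x\,\mathfrak j^5$ we must check that $\mathfrak j$ has threshold greater than $5$. Every nonzero orbit in $\C^{32}$ meets the slice $\C\oplus\wedge^2\C^6$ at a pure spinor, on which $q$ is $t^2$ plus the cubic Pfaffian. There $\mathfrak j$ is generated by $t$ and the $4\times4$ Pfaffians, so its threshold is $1+\min(6,\frac{15}2)=7$. As $\mathfrak j$ is generated by cubics, the origin contributes $32/3$.

\emph{Row 9.} The two lc places map onto the closures of $2A_2$ and $A_2+3A_1$. By Proposition \ref{lc}(2), the third center is their intersection, the closure of $A_2+2A_1$. All three are normal by Proposition \ref{lc}(1) and (F1).

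\medskip
Finally, $A_2\to3A_1$ in $E_8$ and $A_2\to(3A_1)'$ in $E_7$. The orbits $2A_1$, $A_1$, $0$, and $(3A_1)''$ in $E_7$, have height at most two and are normal by Hesselink \cite{He}.

\section{$D_4$ in $E_7$}\label{d4}

We keep the notation of Section \ref{d4a1}. Put $J'=\{3,4,5,6,7\}$ and $J''=\{2,4,5,6,7\}$, so that $Y_{J''}$ resolves the closure of $D_4$. In $\m$, let $X_1$ be the closure of the orbit $(3^3,1^3)$, and let $X'$ and $X''$ be the images of $Y^M_{J'}$ and $Y^M_{J''}$. The latter are the closures of the two orbits $(2^6)$, and they are normal \cite{He}. Put $X_0=X'\cup X''$.

For $\Xi\subset X_1$ write $Y(\Xi)=G\times^{P_M}(\Xi+\n_M)$, where $\n_M$ is the nilradical of $\mathfrak p_M$. Then $Y_J$ maps onto $Y(X_1)$ and $Z_0$ maps onto $Y(X_0)$.

\step1 \emph{The map $H^0(Y_J,\theta)\to H^0(Z_0,\theta)$ is onto.}

Twist the Koszul complex of $Z_0$ by $\theta$. Its terms in degrees $1$ to $5$ are sums of the bundles in Lemma \ref{gram} with $c=1$. The last term is the line bundle $\lambda=(4,4,4)+\theta=4\om_5-5\om_1$, and we need $H^6(J,\lambda)=0$.

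Use \eqref{ind} for the wall at $\al_1$. By Bott's theorem, $\cO(-5)$ on $T^*\PP^4$ has higher cohomology only in degrees $3$ and $4$, where it is one-dimensional. These two groups induce to the dominant line bundle $2\om_5$ for the maximal parabolic at $\al_5$, so they contribute nothing to $H^6$.

The contraction of $T^*\PP^4$ is small, so its module of sections is that of $\cO(5)$ on the dual cotangent bundle. This induces to the line bundle $5\om_2-\om_5$ for $\{1,3,4,6,7\}$. One reflection, with $K=A_6$ and $r=1$, turns it into the dominant weight $2\om_2+\om_4$. Hence $H^6(J,\lambda)=0$.

\step2 \emph{The map $H^0(Y(X_0),\theta)\to H^0(J'',\theta)$ is onto.}

The ring $\C[X']$ is the multiplicity-free sum of the representations with highest weights $(a,a,b,b,c,-c)$, where $a\ge b\ge c\ge0$. For $X''$ the last sign is reversed. So the ideal of $X''$ in $X_0$ is the part of $\C[X']$ with $c>0$. This is the module of sections on $Y_{J'}^M$ of the weight $(1,1,1,1,1,-1)$ of the Pfaffian.

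The cokernel of our map therefore embeds in $H^1(J',2\om_2-\om_1)$. One reflection, with $K=A_6$ and $r=1$, gives the dominant weight $\om_2+\om_7$. So this group is zero.

\step3 Let $p(x)$ be the trace of $x^6$ in the $56$-dimensional representation. For the grading of $D_5(a_1)+A_1$, the gradient $\nabla p$ maps $\g_2$ into $\g_{10}=\g_\theta$. Hence $\nabla p(x)=s(x)e_\theta$ on $X_1+\n_M$, where $s$ is a $P_M$-semi-invariant of weight $\theta$. Multiplication by $s$ turns sections of $\theta$ into functions.

By Steps 1 and 2, for every $f\in H^0(J'',\theta)$ there is a section on $Y_J$ whose restriction to $Z_0$ comes from a lift of $f$ to $Y(X_0)$. Its product with $s$ comes from $\C[\g]$, because $D_5(a_1)+A_1$ is normal. So $s\,H^0(J'',\theta)$ lies in the image of $\C[\g]\to\C[Y_{J''}]$.

\step4 The function $s$ is nonzero on $Y_{J''}$. Indeed, the orbit $D_4$ contains a regular nilpotent element of $G_2$, and $p$ restricts to a basic invariant of $G_2$, whose gradient is nonzero there \cite{Kos}. On the other hand, the divisor $E=\{x_{\al_1}=0\}$ maps onto the closure of $D_4(a_1)$. That orbit has height $6$, so $s$ vanishes on $E$.

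Thus $s/x_{\al_1}$ gives an injection $H^0(J'',\theta)\to H^0(J'',\al_1)$. Two reflections with $r=1$, at $\al_3$ and then at $\al_1$, carry $\al_1$ to $\theta$. So the two $G$-modules are isomorphic. They have finite multiplicities, and therefore the injection is bijective.

It follows that $s\,H^0(J'',\theta)$ is the ideal of $E$ in $\C[Y_{J''}]$. The variety $E$ is a $\PP^1$-bundle over the Dynkin resolution of $D_4(a_1)$, which is a normal orbit, so $\C[\g]\to\C[E]$ is onto. Together with Step 3, this shows that $\C[\g]\to\C[Y_{J''}]$ is onto. Hence $D_4$ is normal.

\section{The non-normal nilpotent varieties}

We have proved normality for every orbit not listed in Theorem \ref{main}. The listed orbits are non-normal by \cite[7.8]{B2}; the list is reproduced in \cite{AM}. This completes the proof of Theorem \ref{main}.

\section{Conclusions}

Together with \cite{KP1,KP2,S2,Kr,B3,S1}, Theorem \ref{main} decides the normality of every nilpotent orbit closure in every complex simple Lie algebra. Theorem \ref{codim2} and Proposition \ref{lc} rest on vanishing theorems in characteristic zero. We make no claim about good positive characteristic, where substitutes for them would be needed.

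\end{document}
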